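\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tail}{\mathrm{tail}}
\newcommand{\head}{\mathrm{head}}
\newcommand{\rk}{\mathrm{rank}}

\begin{document}

\title{Minimum-Cost Flow in Directed Planar Graphs in Strongly Polynomial $n^{1.5+o(1)}$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A minimum-cost flow in a directed planar graph with arbitrary real costs, capacities and supplies can be found in $n^{1.5+o(1)}$ expected time. The bound does not depend on the numbers in the input. The best such bound known before was $O(n^2\log n)$.
\end{abstract}

\section{Introduction}
The subject of this paper is the minimum-cost flow problem in directed planar graphs with many sources and sinks.
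\begin{itemize}
\item {\em Input:}
\begin{itemize}
\item a directed planar graph with $n$ nodes and arcs in total
\item a real cost and a non-negative, possibly infinite, capacity for each arc
\item a real supply for each node (negative at the sinks)
\end{itemize}
\item {\em Output:} a cheapest flow that meets the supplies and respects the capacities, if one exists.
\end{itemize}

\begin{theorem}\label{thm:main}
There is a Las Vegas algorithm for this problem that performs $n^{1.5+o(1)}$ arithmetic operations and comparisons in expectation.
\end{theorem}

No floor operation on reals is assumed. We round only numbers of polynomial magnitude, by binary search.

Without costs, planar flow is well understood. Mozes~\cite{Mozes10} solved maximum flow with multiple sources and sinks in $O(n^{1.5}\log n)$ time, and Borradaile et al.~\cite{BKMNW} reduced this to $O(n\log^3 n)$. Both bounds hold for real capacities. With costs, the fast algorithms need bounded integers. They take near-linear time in planar graphs~\cite{Dong}, and almost-linear~\cite{CKLPPS} or, very recently, near-linear~\cite{NL26} time in general graphs, always multiplied by logarithms of the input numbers. Earlier, Karczmarz and Sankowski~\cite{KS19} treated planar graphs with unit capacities. For real data, the best bound we know of is $O(n^2\log n)$, from Orlin's algorithm~\cite{Orlin93} with linear-time planar shortest paths~\cite{HKRS}.

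The difficulty is that the costs and the flow values can each range over $\Omega(n)$ scales. We divide both ranges into about $\sqrt n$ bands and treat one pair of bands at a time. Within a pair, only about $\sqrt n$ arcs carry data that matter. The other arcs matter only through reachability, so a small emulator can replace them. Two facts make this efficient. First, each arc takes part in only about $\sqrt n$ of the $n$ pairs. Second, within a cost band it suffices to know the {\em order} of the optimal potentials at about $\sqrt n$ nodes. This order can be learned with about $\sqrt n$ mistakes, each of which costs about $\sqrt n$ time.

Fixing variables by proximity goes back to Tardos~\cite{Tardos}. Compressing uncapacitated arcs to reachability information is central to the maximum flow algorithms of~\cite{Orlin13,DOSV}. Our order learner specializes the cutting-plane method of Atkinson and Vaidya~\cite{AV}. We also need a solver for real supplies and small integer costs. It uses the barrier potential and the contraction rule of the incremental algorithms in~\cite{CKLMP}, and a randomized form of the rebuilding game of~\cite{CKLPPS}.

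\section{Preliminaries}
\subsection{Flows and Slacks}
Replace each arc $vw$ of finite capacity $u$ by a new node $z$ of supply $-u$, an arc $vz$ of the original cost and an arc $wz$ of cost zero, and add $u$ to the supply of $w$. This preserves planarity and removes all capacities. Let $m=O(n)$ be the resulting number of arcs.

Let $W$ be the space of circulations of a graph $G$. Its orthogonal complement consists of the {\em tensions} $\nabla y$, where $(\nabla y)_e=y(\tail(e))-y(\head(e))$. An {\em instance} is a triple $(G,f,c)$, where $c$ is the cost vector and $f$ is any arc vector with the required supplies. A {\em flow} is a non-negative $x\in f+W$. A {\em slack vector} is a non-negative $s\in c+W^\perp$. A {\em pair} $(x,s)$ consists of one of each, and is {\em optimal} if $x_es_e=0$ for all $e$. The optimal pairs are those in which $x$ minimizes $\ip cx$ and $s$ minimizes $\ip fs$.

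The vectors in $f+W$ and $c+W^\perp$ are called {\em representatives}; they define the same instance. An instance is {\em feasible} if it has a pair. This happens exactly when $f$ has a non-negative sum on every directed cut and $c$ has a non-negative sum on every directed cycle.

If $G$ is planar with dual $G^*$, then the circulations of $G^*$ are the tensions of $G$. Hence $(G^*,c,f)$ is the same instance with flows and slack vectors exchanged.

Given a pair, we may delete some arcs and contract others. The restriction of the pair defines an instance on the minor. The flows of the deleted arcs and the slacks of the contracted arcs are then {\em frozen}.

Let $N=\Theta(m^2)$ be a power of two. Every graph below has at most $N/2$ arcs. So every circulation has a {\em conformal decomposition} into at most $N/2$ simple cycles, each of which agrees with it in sign. The same holds for tensions and cuts.

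We write $a\lesssim b$ for $a\le N^{O(1)}b$, where the exponent is an absolute constant. We let $\Lambda$ be a fixed power of $N$ that is much larger than all the factors hidden in this way. None of these factors depends on $\Lambda$.

\subsection{Nearly Optimal Pairs}
A pair is {\em $(\Delta,C)$-optimal} if every arc has $x_e\le\Delta$ or $s_e\le C$. Each member of such a pair is called {\em $(\Delta,C)$-good}.

\begin{lemma}[mixing lemma]\label{lem:mix}
If $(x,s)$ and $(x',s')$ are $(\Delta,C)$-optimal, then $(x,s')$ is $(N\Delta,NC)$-optimal.
\end{lemma}
\begin{proof}
Let $x_e>N\Delta$. If $x'_e>\Delta$ then $s'_e\le C$. Otherwise the decomposition of $x-x'$ has a cycle of value more than $\Delta$ that uses $e$ forward. Its forward arcs have $x>\Delta$, so $s\le C$. Its backward arcs have $x'>\Delta$, so $s'\le C$. Since $s-s'$ is a tension,
\[\sum_{\rm forward}s'+\sum_{\rm backward}s=\sum_{\rm forward}s+\sum_{\rm backward}s'\le NC.\qedhere\]
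\end{proof}

Two instances on one graph are {\em $(\delta,\varepsilon)$-close} if they have representatives with $\|f-f'\|_\infty\le\delta$ and $\|c-c'\|_\infty\le\varepsilon$.

\begin{lemma}[perturbation lemma]\label{lem:pert}
If two feasible instances are $(\delta,\varepsilon)$-close, then every pair of the first is within $(N\delta,N\varepsilon)$, entrywise, of a pair of the second.
\end{lemma}
\begin{proof}
The vector $z=x+f'-f$ lies in $f'+W$ and satisfies $z\ge-\delta$. Take a flow $x'$ of the second instance and decompose $x'-z$. Cap the value of each cycle at $\delta$ and add the cycles to $z$. The result is non-negative and within $N\delta$ of $x$. For slack vectors use cuts.
\end{proof}

\subsection{Tools}
We use the following results. Two dynamic data structures are stated in Section~\ref{sec:int}.
\begin{itemize}
\item Minimum-cost flow with $m$ arcs and integer data bounded by $U$ takes $m^{1+o(1)}\log^2U$ time~\cite{CKLPPS}.
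\item Shortest paths with real, possibly negative, lengths take $m^{1+o(1)}$ time with high probability~\cite{HLLZ}. We use this to find slack vectors with given bounds on their entries. If the algorithm returns no valid distances in its allotted time, we conclude that no such vector exists.
\item Symmetric diagonally dominant systems can be solved in near-linear time~\cite{ST}.
\item In $O(m\log m)$ time one can give each node of a planar digraph $O(\log m)$ out-labels and in-labels of the form $(P,i)$, with $i$ an integer, such that $u$ reaches $v$ exactly when $u$ has an out-label $(P,i)$ and $v$ has an in-label $(P,j)$ with $i\le j$~\cite{Thorup}.
\end{itemize}

Let $T$ be a set of {\em terminal arcs} in a planar graph $H$, and call the other arcs {\em free}. Compute the labels for $H-T$. Make a node for each label of an end of $T$, chain the labels with the same $P$ in increasing order, and add arcs from each end to its out-labels and to each end from its in-labels. Finally add $T$. The resulting {\em emulator} $\widehat H$ has $O(|T|\log m)$ arcs. Reachability through free arcs between the ends of $T$ is the same in $H$ and $\widehat H$. (This use of Thorup's labels is known; see~\cite{KW26}.)

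\begin{lemma}[transfer lemma]\label{lem:transfer}
Let $f$ and $c$ be supported on $T$. The following hold in both directions between $H$ and $\widehat H$.
\begin{enumerate}
\item Every flow on one graph agrees on $T$ with a flow on the other.
\item For every slack vector $c+\nabla y$ on one graph there is a slack vector $c+\nabla y'$ on the other with $y'=y$ at the ends of $T$. If the first is $(\Delta,C)$-good, then every such second vector is $(N\Delta,NC)$-good.
\end{enumerate}
\end{lemma}
\begin{proof}
Decompose the flow on the free arcs into cycles and paths between ends of $T$. Drop the cycles and replace each path by a free path in the other graph. This proves item 1.

For item 2, let $y'(v)$ be the least $y(u)$ over the ends $u$ that reach $v$ by free arcs, or the maximum of $y$ if there is no such $u$. For the last claim, transfer a flow that is $(\Delta,C)$-optimal with the first vector. A free arc that receives more than $N\Delta$ lies on a path of value more than $\Delta$. The total slack of this path is the difference of the potentials at its ends. It is the same in both graphs, and so is at most $NC$.
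\end{proof}

\begin{lemma}[sparse representatives]\label{lem:sparse}
There are $\alpha=m^{o(1)}$ and an almost-linear time procedure {\rm Sparsify}$(G,f,k)$ that returns $f'\in f+W$ and the $(k+1)$st largest value $\delta$ of $|f'_e|$ (zero if there is none). For any $x\in f+W$ fixed in advance, with high probability, if $\delta>0$ then more than $k/\alpha$ arcs have $|x_e|\ge\delta/N$.
\end{lemma}
\begin{proof}
We sample a spanning forest in which every arc has expected stretch at most $\alpha/2$, by the randomized form of the construction in~\cite{AKPW}. Let $\beta=2^{-\sqrt{\log m}}$. Carve the undirected graph into breadth-first balls with geometric radii of mean $1/\beta$, contract their trees, and repeat. An arc survives $i$ repetitions with probability $O(\beta)^i$. If it is absorbed in repetition $i$, its stretch is $O(\log m/\beta)^i$ with high probability. Summing over $i=O(\sqrt{\log m})$ gives $m^{o(1)}$.

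Let $f'$ be the representative supported on the forest. It is obtained by rerouting each $x_e$ along the forest path of $e$. Let $\tau$ be the $(\lfloor k/\alpha\rfloor+1)$st largest $|x_e|$. With probability at least $1/2$, the paths of the arcs with $|x_e|>\tau$ have at most $k$ arcs in total. Then $\delta\le N\tau$. Sample $O(\log m)$ forests and keep the one with the least $\delta$.
\end{proof}

\section{The Algorithm}
Let $k=\lceil\sqrt m\rceil$. Besides Sparsify, the algorithm calls three subroutines.
\begin{itemize}
\item IntegerCostFlow -- finds an optimal pair, or reports infeasibility, when the costs are integers of magnitude $N^{O(1)}$. The supplies may be real and the graph need not be planar. It takes almost-linear time (Section~\ref{sec:int}). By subdividing arcs, it also finds flows with given upper bounds.
\item Sharpen -- turns a $(\Delta,C)$-optimal pair of a planar instance into a $(\Delta/N^2,C/N^2)$-optimal pair, in almost-linear time (Section~\ref{sec:sharpen}).
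\item Step -- handles one band of flow values. It is specified in Lemma~\ref{lem:step} and implemented in Section~\ref{sec:step}.
\end{itemize}
We charge every call for at least $k$ arcs, so that $N$ is polynomial in the size of its input. We assume that all randomized subroutines succeed, which happens with high probability. Feasibility of the input is tested first. For the analysis, fix an optimal pair $(x^*,s^*)$.

\begin{algorithm}\caption{MinCostFlow$(G,f,c)$}
\begin{algorithmic}[1]
\STATE $\Theta\leftarrow\emptyset$
\LOOP
\STATE $(c',\theta)\leftarrow$ Sparsify$(G^*,c,k)$, and $Q\leftarrow\{e:|c'_e|>\theta\}$
\STATE find any pair $(x^0,s^0)$ and compute the widths of the arcs
\STATE build a balanced binary tree whose leaves are the intervals into which $\Theta$ cuts $[0,\infty]$
\STATE $(x,s)\leftarrow$ Process(root, $G$, $x^0$, $s^0$)
\STATE {\bf if} $\theta=0$ {\bf then return} $x$
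\STATE remove the arcs with $s_e>N\eta_0$, and then the arcs that no remaining flow uses \label{line:remove}
\STATE add the new thresholds to $\Theta$
\ENDLOOP
\end{algorithmic}
\end{algorithm}

An iteration of the loop is a {\em round}. It deals with one band of costs. The at most $k$ arcs of $Q$ are {\em special} and the others are {\em ordinary}. The tree will have depth at most $D=\log_2N$. The accuracy at depth $h$ is
\[\eta_h=\theta\Lambda^{h-D-2}\qquad(0\le h\le D+1).\]

Let $G^t$ consist of $G$ and the reverses of the arcs with $x^0_e\ge t$. The {\em width} $\xi_e$ is the largest $t\le\infty$ for which the ends of $e$ are strongly connected in $G^t$. All widths are found in $O(m\log m)$ time~\cite{Tarjan}.

Each tree node stands for the union $[\Delta^-,\Delta]$ of the intervals below it. At depth $h$, Process receives a minor of $G$ with a $(\Delta,\eta_h)$-optimal pair, and returns a $(\Delta^-,\eta_h)$-optimal pair.

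\begin{algorithm}\caption{Process(node $\nu$ of depth $h$ with interval $[\Delta^-,\Delta]$, graph $J$, $x$, $s$)}
\begin{algorithmic}[1]
\WHILE{$\Delta>\Delta^-$}
\STATE if $\nu$ is a leaf let $\Delta'=\Delta^-$; otherwise let $\nu'$ be the child whose interval $[\Delta',\Delta]$ ends at $\Delta$
\STATE obtain $H$ from $J$ by contracting the tied ordinary arcs and deleting the arcs of width less than $\Delta'$ \label{line:reduce}
\IF{$\nu$ is a leaf}
\STATE $(Z,\Delta_1)\leftarrow$ Step$(H,\Delta')$
\ELSE
\STATE $(\bar x,\bar s)\leftarrow$ Process$(\nu',H,x|_H,s|_H)$
\STATE $Z\leftarrow\{e:\bar s_e>\Lambda\eta_{h+1}\}$ and $\Delta_1\leftarrow\Delta'$
\ENDIF
\STATE add to $Z$ the arcs deleted in Line~\ref{line:reduce}
\STATE find a pair $(x,s)$ of $J$ with $x\le\Lambda^5\Delta_1$ on $Z$ and $s\le2\Lambda^5\theta$ outside $Z$ \label{line:lift}
\STATE apply Sharpen until $(x,s)$ is $(\Delta_1/\Lambda^4,\eta_h)$-optimal \label{line:sharpen}
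\STATE $\Delta\leftarrow\max\{\Delta',\Delta_1/\Lambda^4\}$
\ENDWHILE
\RETURN $(x,s)$
\end{algorithmic}
\end{algorithm}

In Line~\ref{line:reduce}, an arc is {\em tied} if it lies on a directed cycle of the graph formed by the arcs with $s_e\le\eta_{h+1}$ and the reverses of the arcs with $x_e>\Lambda\Delta$. We regard $H$ as having depth $h+1$ and interval $[\Delta',\Delta]$. Line~\ref{line:sharpen} needs $O(\log m)$ calls.

An iteration at a leaf is {\em full} if it ends with $\Delta>\Delta^-$. If the full iterations of a leaf end at $\Delta^{(1)}>\dots>\Delta^{(q)}$, then $\Delta^{(1)},\dots,\Delta^{(q-1)}$ are the {\em new thresholds} of that leaf.

\begin{lemma}[specification of Step]\label{lem:step}
Suppose $H$ satisfies Lemma~\ref{lem:inv} below. Then {\rm Step}$(H,\Delta')$ returns $\Delta_1\ge\Delta'$ and a set $Z$ of arcs such that:
\begin{enumerate}
\item $x^*\lesssim\Lambda^4\Delta_1$ on $Z$.
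\item $H$ has a slack vector that is at most $2\Lambda^5\theta$ outside $Z$.
\item If $\Delta_1>\Lambda\Delta'$, then at least $k$ ordinary arcs of $H$ have $x^*_e\ge\Delta_1/(2N)$.
\end{enumerate}
A call takes $(|H|+k)m^{o(1)}$ time, apart from work that totals $k^2m^{o(1)}$ over a round.
\end{lemma}

\subsection{Correctness}
Fix a round in which $G$ contains the support of $x^*$. Let $X_e\le\infty$ be the supremum of $x_e$ over all flows of $G$.

\begin{lemma}\label{lem:width}
If $\xi_e<\infty$, then $e$ enters a node set $S_e$ that no arc leaves. All arcs entering $S_e$ have width at most $\xi_e$, and every vector in $f+W$ has sum at most $N\xi_e$ on them. Moreover, $\xi_e\le X_e\le N\xi_e$ for every arc.
\end{lemma}
\begin{proof}
Let $S_e$ be the set reached from $\head(e)$ by arcs and by reverses of arcs with $x^0>\xi_e$. It does not contain $\tail(e)$. The arcs entering it have $x^0\le\xi_e$ and width at most $\xi_e$. Their sum is the same for all vectors in $f+W$. For the lower bound on $X_e$, either $x^0_e\ge\xi_e$ or we can push $\xi_e$ around a cycle of $G^{\xi_e}$ through $e$.
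\end{proof}

Call a flow of $G$ {\em cheap} if it is supported on arcs with $s^*_e\le N^2\eta_0$. In particular $x^*$ is cheap.

\begin{lemma}\label{lem:inv}
Every instance $H$ of depth $h$ with interval $[\Delta',\Delta]$ satisfies the following.
\begin{enumerate}
\item Every arc contracted so far is ordinary, has width at least $\Delta$, has frozen slack at most $\eta_h$, and has $s^*_e\lesssim\eta_h$.\label{inv:con}
\item Every arc deleted so far has width less than $\Delta'$. Its frozen flow and $X_e$ are $\lesssim\Delta'$.\label{inv:del}
\item For every cheap flow $x'$, the restriction of $(x',s^*)$ defines an instance that is $(\lesssim\!\Delta',\lesssim\!\eta_h)$-close to $H$. Hence $H$ has a $(\lesssim\!\Delta',\lesssim\!\eta_h)$-optimal pair within the same distance of this restriction. For $x'=x^*$ we call it the {\em reference pair}.\label{inv:ref}
\item If $h\ge1$, every cheap flow is at most $\Lambda^2\Delta$ on the ordinary arcs of $H$.\label{inv:small}
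\end{enumerate}
\end{lemma}
\begin{proof}
The claims are trivial at the root. Suppose they hold for $J$ at depth $h$. Let $H$ be obtained in Line~\ref{line:reduce} from a $(\Delta,\eta_h)$-optimal pair $(x,s)$.

Consider an arc $e$ of $J$ with $\xi_e<\Delta$. By Lemma~\ref{lem:width} and item~\ref{inv:con}, no arc contracted earlier crosses $S_e$. Frozen flows are non-negative, so $x$ has sum at most $N\xi_e$ on the arcs of $J$ entering $S_e$. This gives item~\ref{inv:del}. It also shows that $e$ is not tied, since a cycle through $e$ would have to leave $S_e$ along the reverse of an arc with $x>\Lambda\Delta$.

Next take a cycle that makes an arc tied, and let $s^r$ be the reference slack vector of $J$. The backward arcs of the cycle have $s^r\lesssim\eta_h$ by the mixing lemma. Its forward arcs have $s\le\eta_{h+1}$. Since $s^r-s$ is a tension, the forward arcs have $s^r\lesssim\eta_{h+1}$, and so $s^*\lesssim\eta_{h+1}$. This proves item~\ref{inv:con}. The errors inherited from $J$ are smaller than $\eta_{h+1}=\Lambda\eta_h$, so the hidden exponents do not grow with $h$.

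For item~\ref{inv:ref}, take $z\in f+W$ that has the frozen values on the deleted arcs. Its restriction is a representative for $H$. In the decomposition of $x'-z$, the cycles that meet deleted arcs have total value $\lesssim\Delta'$. The other cycles restrict to circulations of $H$. The same argument with cuts applies to $s^*$. Now use the perturbation lemma.

For item~\ref{inv:small}, let $x'$ be cheap and let $e$ be an arc of $J$ with $x'_e>\Lambda^2\Delta$. We show that $e$ is tied. If $x_e>\Lambda\Delta$, then $e$ and its reverse form the required cycle. Otherwise let $x''$ be the flow of $J$ that item~\ref{inv:ref} provides for $x'$. The decomposition of $x''-x$ has a cycle of value more than $\Lambda\Delta$ that uses $e$ forward. Its backward arcs have $x>\Lambda\Delta$. Its forward arcs have $x''>\Lambda\Delta$, so $s\le\eta_{h+1}$ on them by the mixing lemma.
\end{proof}

\begin{lemma}\label{lem:lift}
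The pair sought in Line~\ref{line:lift} exists.
\end{lemma}
\begin{proof}
The flow and the slack vector can be found separately. We have $x^*\lesssim\Lambda^4\Delta_1$ on $Z$. For deleted arcs this is item~\ref{inv:del} of Lemma~\ref{lem:inv}. For the other arcs it follows from Lemma~\ref{lem:step}, or from mixing $\bar s$ with the reference flow of $H$. So the reference flow of $J$ is a suitable flow.

In both cases $H$ has a slack vector $s|_H+\nabla y$ that is at most $2\Lambda^5\theta$ outside $Z$. On $J$, the vector $s+\nabla y$ keeps the frozen slacks of the contracted arcs, but may be negative on the deleted arcs. The deleted arcs are exactly those that join different strong components of $G^{\Delta'}$, and all contracted arcs lie inside components. So adding to $y$ a large multiple of a topological numbering of the components repairs the deleted arcs and changes nothing else.
\end{proof}

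Lemmas~\ref{lem:inv} and~\ref{lem:lift} are proved together, by induction along the execution. They show that the root call returns a $(0,\eta_0)$-optimal pair. Termination of the leaves is shown in Lemma~\ref{lem:theta}.

\begin{lemma}\label{lem:round}
If $\theta=0$, the round returns an optimal flow. Otherwise Line~\ref{line:remove} keeps the support of $x^*$ and removes at least $k/\alpha$ arcs, and every flow of the remaining graph is cheap.
\end{lemma}
\begin{proof}
If $\theta=0$ then $\eta_0=0$. Otherwise, by the mixing lemma, $x^*_e=0$ whenever $s_e>N\eta_0$. Any remaining flow is $(0,N\eta_0)$-optimal with $s$, so it is cheap by the mixing lemma. Each remaining arc is used by such a flow, and therefore has $s^*_e\le N^2\eta_0<\theta/N$. By Lemma~\ref{lem:sparse}, applied to $s^*$ in $G^*$, more than $k/\alpha$ arcs had $s^*_e\ge\theta/N$.
\end{proof}

The unused arcs in Line~\ref{line:remove} are the arcs of width zero with respect to $x$, so they are found in linear time.

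\subsection{Running Time}
By Lemma~\ref{lem:round} there are $R=O(\alpha m/k)$ rounds.

\begin{lemma}\label{lem:theta}
Every leaf terminates. At all times $|\Theta|=O(m/k)$, and consecutive thresholds differ by a factor of at least $\Lambda$.
\end{lemma}
\begin{proof}
Consider a full iteration that lowers $\Delta$ to $\Delta_{\rm new}=\Delta_1/\Lambda^4$. By Lemma~\ref{lem:step} and item~\ref{inv:small} of Lemma~\ref{lem:inv}, at least $k$ arcs have $\Delta_1/(2N)\le x^*_e\le\Lambda^2\Delta$. Hence $\Delta_{\rm new}\le\Delta/\Lambda$, and at least $k$ values of $x^*$ lie in $(\Delta_{\rm new},\Lambda^2\Delta]$. Among full iterations with disjoint ranges, a value of $x^*$ is counted at most four times. So there are at most $4m/k$ of them. The new thresholds are chosen so that, once $\Theta\ne\emptyset$, each of its intervals contains the range of a full iteration.
\end{proof}

\begin{lemma}[staircase lemma]\label{lem:stair}
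Over all rounds, an arc is an ordinary arc in the graphs of $O((R+m/k)\log m)$ tree nodes.
\end{lemma}
\begin{proof}
Let $X^j_e$ be the value of $X_e$ in round $j$. Take it to be zero after $e$ is removed and after the last round. It is non-increasing in $j$.

Suppose $e$ is ordinary and present at a non-root node with interval $[\Delta',\Delta]$ in round $j$. Since $e$ was not deleted, $\Delta'\le\xi_e\le X_e^j$. By Lemma~\ref{lem:round} and item~\ref{inv:small} of Lemma~\ref{lem:inv}, $X^{j+1}_e\le\Lambda^2\Delta$. So the interval meets $[X^{j+1}_e/\Lambda^2,X^j_e]$.

At each depth, the number of such nodes is $O(1)$ plus the number of final thresholds in $(X^{j+1}_e,X^j_e]$. These ranges are disjoint for different $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apart from recursive calls and the last term of Lemma~\ref{lem:step}, an iteration of Process takes $(|J|+k)m^{o(1)}$ time. A node performs at most two iterations, plus one for each new threshold. The iterations charged to thresholds cost $(m/k)\,m^{1+o(1)}$ in total. By the staircase lemma, the ordinary arcs in the other iterations cost $(R+m/k)\,m^{1+o(1)}$. There are $O(Rm/k)$ nodes, each of which pays $km^{o(1)}$ for special arcs and overhead. The last term of Lemma~\ref{lem:step} contributes $Rk^2m^{o(1)}$. The total is
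\[\left(\frac{m^2}{k}+mk\right)m^{o(1)}=m^{1.5+o(1)}.\]
We certify the output by computing a complementary slack vector. If this fails, or if the time bound is exceeded, we start again.
\end{proof}

\section{The Planar Subroutines}
\subsection{Sharpening}\label{sec:sharpen}
We need Sharpen for emulators as well as for planar graphs.

\begin{lemma}\label{lem:sharpen}
{\rm Sharpen} can be implemented in almost-linear time on a planar instance. It can be implemented in $|T|m^{o(1)}$ time on an emulator $\widehat H$ with data supported on $T$, given an emulator $\widehat{H^*}$ of the dual for the same set $T$.
\end{lemma}
\begin{proof}
We show how to pass from $(\Delta,C)$ to $(\Delta/N^3,NC)$, and symmetrically to $(N\Delta,C/N^3)$. Doing both proves the lemma. Nothing needs to be done for a parameter that is zero.

Let $\delta=\Delta/N^4$. Let $\tilde x$ be an integer vector with entries $N^{O(1)}$ such that
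\begin{equation}\label{eq:round}
0\le\delta\tilde x_e\le x_e,\qquad \delta\tilde x_e\ge\min\{x_e,2N\Delta\}-N\delta .
\end{equation}
Let $(\hat x,\hat s)$ be optimal for the instance with data $(\delta\tilde x,c)$. The pair $(\delta\tilde x,s)$ is $(\Delta,C)$-optimal for that instance. By the mixing lemma, $\hat s_e\le NC$ whenever $\delta\tilde x_e>N\Delta$.

The vector $x-\delta\tilde x+\hat x$ is a flow of the original instance. Wherever it exceeds $N\delta$, either $\hat x_e>0$ or $\delta\tilde x_e>N\Delta$. So $\hat s$ is $(N\delta,NC)$-good. A matching flow is found by IntegerCostFlow with upper bounds.

The symmetric operation caps and rounds the slacks instead. Its auxiliary instance has small integer costs, so IntegerCostFlow solves it on any graph. In a planar graph the first operation is the second one applied to the dual.

It remains to find $\hat s$ on $\widehat H$. The circulation $x-f$ equals $x$ on the free arcs. Decompose it, cap each cycle value at $2N\Delta$, and round it down to a multiple of $\delta$. This shows that some integer circulation $z$ with entries $N^{O(1)}$ satisfies~\eqref{eq:round} on the free arcs. We find one by an integer flow computation. Let $\tilde x=z$ on the free arcs and $\tilde x_e=\lfloor\min\{x_e,2N\Delta\}/\delta\rfloor$ on $T$.

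The representative $\tilde f=\tilde x-z$ is supported on $T$, and $\hat s$ must minimize $\ip{\tilde f}{s}$. By the transfer lemma and duality, the slack vectors of $\widehat H$ have the same restrictions to $T$ as the flows of $(\widehat{H^*},c,\tilde f)$. So IntegerCostFlow on $\widehat{H^*}$ gives $\hat s$ on $T$. Any extension to a slack vector of $\widehat H$ is optimal, and one is found by shortest paths.
\end{proof}

\subsection{Learning an Order}
The ends of the special arcs are called {\em ports}. During a round we report {\em relations} $a\to b$ between ports. The strong components of the reported relations are the {\em classes}. The learner gives the classes distinct integer ranks between $1$ and $2k$. A relation $a\to b$ is {\em violated} if $\rk(b)>\rk(a)$.

\begin{lemma}\label{lem:learn}
There is a learner for which any adaptive sequence of reports, each violated when it is made, has length $O(k\log^2k)$. Its total time is $k^{2+o(1)}$.
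\end{lemma}
\begin{proof}
We keep a real vector $z$ on the ports and rank the classes by the values of $z$ at chosen representatives. We also keep constraints $\sigma_i(z)=\ip{a_i}{z}+\beta_i>0$, each with a {\em scale} $\kappa_i$. The box constraints $-1<z(u)<2$ are permanent and have scale $3$. Let
\[\psi(z)=\sum_i\ln\frac{\kappa_i}{2\sigma_i(z)},\qquad M=\sum_i\frac{a_ia_i^\top}{\kappa_i^2}.\]
Initially $z$ is the center of the box and $\psi(z)=0$. We maintain that the Newton decrement of $\psi$ at $z$ is at most $0.01$, and use the standard properties of such points~\cite[Ch.~4]{Nesterov}. For a vector $a$, let $r(a)$ be an estimate with $\|a\|_{M^{-1}}\le r(a)\le2\|a\|_{M^{-1}}$. There are two kinds of operations.

{\em Adjust.} While $\rho=\max_i\sigma_i(z)/\kappa_i>1$, take a constraint $i$ that attains the maximum. If $\kappa_i\ge100\,r(a_i)$, drop it. Otherwise double $\kappa_i$.

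{\em Add.} A report that closes a cycle merges classes, which happens fewer than $2k$ times. For any other report, let $u\to v$ be the corresponding representatives and let $a=\mathbf 1_u-\mathbf 1_v$. Then $\ip az\le0$. Add a constraint with this $a$, with current value $100\,r(a)$ and with scale $400\,r(a)$. Its constant $\beta$ is at least $100\,r(a)$. Then adjust.

Each operation raises $\psi(z)$ by at least $\ln2$. It changes the gradient by at most $0.01$ in the inverse Hessian norm. For a drop this is because the Hessian dominates $M/\rho^2$, and for an addition it is because the Hessian dominates $M$. So $O(1)$ Newton steps restore the invariant and lower $\psi$ by less than $0.1$. All matrices are symmetric and diagonally dominant.

Let $p$ be the number of constraints, and consider the first $k^2$ operations. At any time there is a vector $z^*$ with entries in $[0,1]$ that is constant on classes, separates distinct classes by at least $1/(2k)$, and has $z^*(u)\ge z^*(v)$ for every reported $u\to v$. It satisfies $\sigma_i(z^*)\ge\beta_i$ for every added constraint.

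At an addition, $\ip a{z^*-z}\ge1/(2k)$. Also $\|z^*-z\|_M=O(p)$, because $z^*$ is feasible and $z$ is near the analytic center. Hence $r(a)\ge k^{-O(1)}$. So all added $\beta_i$ and all $\kappa_i$ are at least $k^{-O(1)}$, while the box gives $\kappa_i=O(1)$. Therefore
\[\psi(z)\le\psi(z^*)+0.1=O(p\log k).\]

To bound $p$, order the added constraints by the time their scale was last set. Let $M_i$ be the part of $M$ due to the box and the constraints before $i$. When $\kappa_i$ was set, the matrix then current dominated $M_i$. So $\kappa_i\le800\|a_i\|_{M_i^{-1}}$, and constraint $i$ multiplies the determinant by at least $1+800^{-2}$. The determinant of $M$ is at most $k^{O(k)}$ times that of the box part, so $p=O(k\log k)$. Thus $\psi(z)=O(k\log^2k)$, which bounds the number of operations.
\end{proof}

\subsection{A Step}\label{sec:step}
We now prove Lemma~\ref{lem:step}. Write $s^*=c'+\nabla y^*$ on $G$, and let $c^Q$ be $c'$ with the ordinary entries set to zero. By item~\ref{inv:con} of Lemma~\ref{lem:inv}, $y^*$ varies by $\lesssim\theta$ inside each node of $H$. So the restriction of $s^*$ to $H$ has a representative within $\lesssim\theta$ of $c^Q$.

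\paragraph{The model.}
Let $(f',\delta')$ be the result of Sparsify on $H$ with parameter $2\lceil\alpha\rceil k$, and let $\Delta_1=\max\{\delta',\Delta'\}$. Lemma~\ref{lem:sparse}, applied to the reference flow, gives item 3 of Lemma~\ref{lem:step}, since at most $k$ arcs are special.

Let $T$ consist of the special arcs of $H$ and the arcs with $|f'_e|>\delta'$. The {\em model} has the data
\[f^\circ_e=f'_e+\Lambda\Delta_1\ \ (e\in T),\qquad c^\circ_e=c^Q_e+\Lambda\theta\ \ (e\text{ special}),\]
and zero elsewhere. It is feasible. Indeed, a directed cut that avoids $T$ has sum zero, and on any other directed cut the added term outweighs the discarded entries. The same holds for directed cycles and special arcs.

Build the emulators $\widehat H$ and $\widehat{H^*}$ for $T$. Put
\[\delta=\Lambda^2\Delta_1,\qquad \varepsilon=\Lambda^2\theta.\]
The model is $(\lesssim\!\Lambda\Delta_1,\lesssim\!\Lambda\theta)$-close to $H$, and to the restriction of $(x^*,s^*)$. By the perturbation lemma it has a $(\delta,\varepsilon)$-optimal pair $(x^r,s^r)$ on $H$ within $(\delta,\varepsilon)$ of that restriction. Write $s^r=c^\circ+\nabla y^r$. Then $\nabla(y^r-y^*)$ is $\lesssim\Lambda\theta$ in absolute value. After a shift on each component, $|y^r-y^*|\le\varepsilon$ at the ports. By the transfer lemma, $s^r$ has a $(\delta,\varepsilon)$-good counterpart on $\widehat H$ with the same potentials at the ports.

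\paragraph{The loop.}
The learner persists throughout the round. So does a set of {\em tight} special arcs, which is initially empty. We maintain
\begin{equation}\label{eq:facts}
y^*(b)\le y^*(a)+\Lambda\varepsilon\ \text{ for reported }a\to b,\qquad s^*_e\le\Lambda\varepsilon\ \text{ for tight }e .
\end{equation}
Step repeats the following on $\widehat H$.
\begin{enumerate}
\item Say that $a\to b$ holds if a path of non-special arcs, possibly empty, leads from $a$ to $b$. If such a relation is violated, report it and start over.
\item For a special arc let $\hat c_e=\rk(\head(e))-\rk(\tail(e))$, plus $1$ if $e$ is not tight. Let $\hat c_e=0$ on the other arcs. By item 1, no directed cycle has negative $\hat c$-cost. Compute an optimal flow $\hat x$ for $(f^\circ,\hat c)$ by IntegerCostFlow.
\item By binary search with shortest paths, find the least $\lambda$, among $0$ and the entries of $\hat x$, for which $\hat x$ is $(\lambda,\Lambda^2\varepsilon)$-good for the model. If $\lambda\le\Lambda^2\delta$, leave the loop.
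\item Sharpen the resulting pair to a $(\lambda/\Lambda^2,\varepsilon)$-optimal pair $(x',s')$. Call an arc {\em large} if $x'_e>\lambda/\Lambda$.
\item If a large special arc is not tight, make it tight. Otherwise consider the relations given by paths of non-special arcs in which large arcs may also be used backward. Report a violated one.
\end{enumerate}
A violated relation is found in linear time by propagating the least rank. By the mixing lemma, large arcs have $s^r\le N\varepsilon$. Non-special arcs have cost zero in the model. So $y^r$ increases by $\lesssim\varepsilon$ along the paths in items 1 and 5, and~\eqref{eq:facts} is preserved.

\begin{lemma}
Item 5 always finds a new tight arc or a violated relation.
\end{lemma}
\begin{proof}
Suppose not. We show that $(\hat x,s')$ is $(\lambda/2,\Lambda^2\varepsilon)$-optimal, which contradicts the choice of $\lambda$.

Let $\hat x_e>\lambda/2$. If $e$ is large then $s'_e\le\varepsilon$. Otherwise the decomposition of $\hat x-x'$ has a cycle $\chi$ of value more than $\lambda/\Lambda$ that uses $e$ forward. Its backward arcs are large. Since $\hat x$ is optimal for $\hat c$ and can be moved against $\chi$, we have $\ip{\hat c}{\chi}\le0$.

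The special arcs split $\chi$ into paths $a_i\to b_i$ of the kind considered in item 5. (If $\chi$ has no special arc, the sums below are empty.) All backward special arcs are tight. Telescoping gives
\[\ip{\hat c}{\chi}=\sum_i\bigl(\rk(a_i)-\rk(b_i)\bigr)+\#\{\text{special arcs of $\chi$ that are not tight}\}.\]
No term is negative, so all terms vanish. Thus $a_i$ and $b_i$ are in the same class, and all special arcs of $\chi$ are tight. Telescoping again and using~\eqref{eq:facts},
\[\ip{c^\circ}{\chi}=\sum_i\bigl(y^*(a_i)-y^*(b_i)\bigr)+\sum_{g\text{ special}}\chi_g\,(s^*_g+\Lambda\theta)\lesssim\Lambda\varepsilon .\]
Now $\ip{s'}{\chi}=\ip{c^\circ}{\chi}$, and $s'\le\varepsilon$ on the backward arcs. Hence $s'_e\le\Lambda^2\varepsilon$.
\end{proof}

Each pass through the loop takes $km^{o(1)}$ time, apart from the learner. Every pass except the last makes a report or a new tight arc. By Lemma~\ref{lem:learn}, this happens $O(k\log^2k)$ times in a round. This gives the time bound of Lemma~\ref{lem:step}.

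On leaving the loop, transfer the slack vector found in item 3 to $H$. This gives a vector $\bar s$ that is $(N\Lambda^2\delta,N\Lambda^2\varepsilon)$-good for the model. Return $Z=\{e:\bar s_e>\Lambda^3\varepsilon\}$. Mixing $\bar s$ with $x^r$ gives $x^*\lesssim\Lambda^2\delta=\Lambda^4\Delta_1$ on $Z$. By the perturbation lemma, the true instance $H$ has a slack vector within $\lesssim\Lambda\theta$ of $\bar s$. This vector is at most $2\Lambda^5\theta$ outside $Z$. This proves Lemma~\ref{lem:step}.

\section{Small Integer Costs}\label{sec:int}
This section implements IntegerCostFlow. Its notation is independent of the previous sections.

\begin{theorem}\label{thm:int}
An instance with $m$ arcs, real supplies, and integer costs of magnitude $m^{O(1)}$ can be solved, or found infeasible, in $m^{1+o(1)}$ time with high probability.
\end{theorem}

Write $\|z\|_\ell=\sum_e\ell_e|z_e|$. We use two deterministic data structures. For polynomially bounded parameters, both have the following guarantees with some $\gamma=m^{o(1)}$ and initialization time $\gamma m$.
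\begin{itemize}
\item The {\em cycle structure}~\cite[Section~3]{CKLMP} has parameters $q,\Gamma,\sigma$. It maintains arc flows in a graph with lengths $\ell$ and gradients $g$, under insertions, deletions and updates of arcs. A call to ApplyCycle does one of two things. It either certifies that $\ip gz\ge-\gamma q\|z\|_\ell$ for all circulations $z$, or adds to the flow a circulation with $\ip gz=-\Gamma$ and $\|z\|_\ell\le\Gamma/q$. It reports every arc whose flow has changed by more than $\sigma/\ell_e$ since its last report or update. An operation takes $\gamma(1+\Gamma/(q\sigma))$ amortized time.
\item The {\em sparsifier}~\cite[Theorem~1.1 and Section~4.3]{KMP} is given an undirected graph with lengths and a terminal set $A$, both of which may change. It explicitly maintains a graph with at most $\gamma(|A|+1)$ edges, on a subset of the nodes that contains $A$. Its distances are never less than the true distances, and between terminals they are at most $\gamma$ times larger. An update takes time $\gamma$.
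\end{itemize}

\subsection{The Process}
Make the costs non-negative by shortest paths. Add a node joined to every node, in both directions, by arcs of large polynomial cost. An optimal flow uses these arcs only if the instance is infeasible.

Multiply the costs by $2m^2+1$ and add independent uniform integers from $\{1,\dots,2m\}$. An optimal flow for the new costs is optimal for the old ones. It is unique with probability at least $1/2$~\cite{GSW}. Indeed, non-uniqueness requires an arc that is zero in one optimum and positive in another. Given the other costs, this happens for at most one value of that arc's cost.

Assume that the optimum $x^*$ is unique. Its support $F^*$ is a forest. Multiply the costs by $m$. Then every residual cycle, other than an arc with its own reverse, costs at least $m$. Lowering the costs outside $F^*$ by $1$ creates no negative cycle. So there is a slack vector $s^\circ$ that is zero on $F^*$ and lies in $[1,U]$ elsewhere, for a known $U=m^{O(1)}$.

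We grow a set $F$ of {\em fixed} arcs, and keep a positive number $x_e$ for each other arc. The vector $x$ is not required to be a flow. The potential is
\[P=\sum_{e\notin F}\bigl(s^\circ_ex_e-\ln x_e\bigr).\]
Initially $x_e=1/(2U)$, so $P=O(m\log m)$.

Let $\varepsilon=m^{-o(1)}$ be chosen below, and let $q=\varepsilon/\gamma$. The changes of $x$ are stored in two cycle structures with $\sigma=q/20$. Their reports let us maintain lengths with $\ell_ex_e\in[1-q/10,1+q/10]$. When a reported $x_e$ is below $1/(4U)$, we reset it to $1/(2U)$, which lowers $P$. When it exceeds $m^3$, we fix $e$ and give it a tiny length $\ell_0=m^{-O(1)}$.

We analyze the process up to the first time an arc outside $F^*$ is fixed. Until then $P\ge-O(m\log m)$, and fixing an arc raises $P$ by $O(\log m)$. Adding to $x$ a vector $z$ with $\|z\|_\ell\le1/4$ changes $P$ by at most
\begin{equation}\label{eq:dP}
\ip{s^\circ}{z}-\sum_{e\notin F}\ell_ez_e+\tfrac q9\|z\|_\ell+2\|z\|_\ell^2 .
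\end{equation}

\paragraph{Centering.}
The first structure has $\Gamma=q^2/10$. Its gradient is $c_e-\ell_e$ outside $F$ and $c_e$ on $F$. By~\eqref{eq:dP}, each circulation it adds lowers $P$ by at least $\Gamma/2$. To {\em center} is to call ApplyCycle until it gives a certificate. By duality there is then $s\in c+W^\perp$ with
\begin{equation}\label{eq:cert}
|s_e-\ell_e|\le\varepsilon\ell_e\quad(e\notin F),\qquad |s_e|\le\varepsilon\ell_0\quad(e\in F).
\end{equation}

\paragraph{Pushing.}
The second structure has zero gradients, quality parameter $1/(3\gamma)$ and $\Gamma=\varepsilon$. Suppose $u$ and $v$ are at undirected distance at most $\lambda$. Insert an arc $vu$ of length $\lambda$ and gradient $-\lambda$, call ApplyCycle, and delete the arc. Some cycle has ratio at most $-1/2$, so the call adds a circulation. The effect is to add to $x$ a signed flow $z$ of value $\varepsilon/\lambda$ from $u$ to $v$, with $\|z\|_\ell\le3\gamma\varepsilon$. By~\eqref{eq:dP} and~\eqref{eq:cert}, a push right after centering changes $P$ by at most
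\begin{equation}\label{eq:push}
\ip{s^\circ-s}{z}+25\gamma^2\varepsilon^2 .
\end{equation}

\paragraph{Phases.}
The supply of a component of $F$ is the sum of the supplies of its nodes. At the start of a phase, let $M$ be the largest absolute supply of a component. If $M=0$ we stop. Otherwise place the supply of each component at one of its nodes. Round it toward zero to a multiple of $M/m^a$, for a large constant $a$, and correct one entry so that the sum is zero. Call the result $b$, and let $k$ be the size of its support.

The phase lasts until all components have absolute supply less than $M/2$. At most $2m$ components ever exist, and each has a non-zero rounded supply in $O(\log m)$ phases. So the values of $k$ sum to $O(m\log m)$.

\begin{lemma}\label{lem:gap}
During a phase let $Y=\sum_{e\notin F}\ell_ex^*_e$. Then $Y/M$ lies between $m^{-O(1)}$ and $m^{O(1)}$, and $b$ is routed by a signed flow of length at most $2Y$. After centering, every signed flow $z$ that routes $b$ has $\ip{s^\circ-s}{z}\le-Y/2$.
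\end{lemma}
\begin{proof}
Let $F_0$ be the set $F$ at the start of the phase. An arc of $F^*\setminus F_0$ carries the sum of some component supplies, so it carries at most $mM$. At least $M/2$ of $x^*$ crosses the boundary of some current component. This gives the bounds on $Y$.

To route $b$, use $x^*$ outside $F_0$, amounts of at most $m^{O(1)}M$ on $F_0$, and a correction for rounding with entries at most $m^{O(1)}M/m^a$. For small $\ell_0$ and large $a$, the arcs of $F$ and the correction contribute negligibly to the length and to $\ip{s^\circ-s}{\cdot}$. The last claim follows for this routing from $s^\circ=0$ on $F^*$ and~\eqref{eq:cert}. It holds for all routings because $s^\circ-s$ is a tension.
\end{proof}

\paragraph{Turns.}
Choose $K=m^{o(1)}$ so large that $d=\lceil\log_Km\rceil+1$ satisfies $(\gamma\log m)^d=m^{o(1)}$. We keep sparsifiers $S_0,\dots,S_d$ for the lengths $\ell$, and a signed flow $z_j$ on each $S_j$. When an edge of $S_j$ disappears, its flow is discarded.

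To {\em rebuild} level $j$, let $b_j$ be $b$ minus the supplies now routed by $z_0,\dots,z_{j-1}$. Make the support of $b_j$ the terminal set of $S_j$. Let $z_j$ be a shortest routing of $b_j$ in $S_j$, which is an integer flow problem.

Let $p_j=\min\{1,K^j/k\}$, so that $p_d=1$. A phase is a sequence of {\em turns}, each of which does the following.
\begin{enumerate}
\item Center.
\item Draw $u$ uniformly from $[0,1]$. In increasing order of $j$, rebuild the levels with $u\le p_j$. The first turn of a phase rebuilds all levels. The flows $z_j$ now route $b$ together. Let $L$ be their total length.
\item Choose a sparsifier edge with probability proportional to its length times its absolute flow. Push between its ends in the direction of that flow, with $\lambda$ equal to its length.
\end{enumerate}
In expectation the push routes $(\varepsilon/L)\,b$. By~\eqref{eq:push} and Lemma~\ref{lem:gap}, the expected change of $P$ is at most
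\begin{equation}\label{eq:drift}
-\frac{\varepsilon Y}{2L}+25\gamma^2\varepsilon^2 .
\end{equation}

\subsection{Analysis}
For a turn let $h=\lfloor\log_2(Y/M)\rfloor$, measured after centering. It lies in a range of length $H=O(\log m)$. Let $\mu_j$ be the largest of the values of $h$ at the latest rebuilds of levels $0,\dots,j$. Let $\mu_{-1}$ be the bottom of the range. A turn is {\em $j$-regular} if $h\ge\mu_j$ before the draw.

\begin{lemma}\label{lem:regular}
In a $d$-regular turn, $L\le AY$, where $A=4(2\gamma)^{d+1}$. The expected number of turns in a phase is at most $B=(H+1)^{d+1}$ times the expected number of $d$-regular turns, plus $kH+1$.
\end{lemma}
\begin{proof}
Let $L_j$ be the length of $z_j$ at its latest rebuild. The length can only have decreased since. In a $d$-regular turn, the value of $Y$ at each of these rebuilds was at most twice its present value. The vector $b_j$ can be routed by routing $b$ and reversing $z_0,\dots,z_{j-1}$. So $L_j\le\gamma(4Y+\sum_{i<j}L_i)$, which gives the first claim.

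Let $n_j$ be the expected number of $j$-regular turns after the first. Consider $\mu_j-\mu_{j-1}\in[0,H]$. It changes only when level $j$ is rebuilt, which has probability $p_j$. It then becomes zero if level $j-1$ is also rebuilt, and $\max\{0,h-\mu_{j-1}\}$ otherwise. A rebuild of level $j$ therefore has the following effect.
\begin{itemize}
\item In a turn that is not $(j-1)$-regular, the difference does not increase.
\item In a turn that is $(j-1)$-regular but not $j$-regular, it decreases by at least $1$.
\item In a $j$-regular turn, it increases by at most $H$.
\end{itemize}
The difference starts at zero for $j\ge1$, and at no more than $H$ for $j=0$. Hence $n_{j-1}\le(H+1)n_j$ for $j\ge1$, and $n_{-1}\le(H+1)n_0+H/p_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Set $\varepsilon=1/(200\gamma^2AB)$. Stop the process after a fixed budget of $m^{1+o(1)}$ turns and centering steps. The argument of Lemma~\ref{lem:regular} is unaffected by stopping.

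Let $t$ be the expected number of turns. By~\eqref{eq:drift} and Lemma~\ref{lem:regular}, the pushes change $P$ in expectation by at most
\[25\gamma^2\varepsilon^2\bigl(t-4(t-O(m\log^2m))\bigr).\]
Every centering step lowers $P$ by at least $\Gamma/2$. Since $P$ starts at $O(m\log m)$, gains $O(m\log m)$ from fixing arcs, and stays above $-O(m\log m)$, the expected numbers of turns and of centering steps are $m^{1+o(1)}$. This bound does not depend on the budget. So a suitable budget is exhausted with probability at most $1/10$.

Fixing an arc outside $F^*$ requires $P\ge m^3/2$. Apart from fixing arcs, the conditional expected increase of $P$ in a step is at most $1$. By the maximal inequality for non-negative supermartingales, this event has probability $o(1)$ within the budget.

There are $m^{1+o(1)}$ changes of length, and each removes at most $\gamma$ edges from each sparsifier. Level $0$ is rebuilt with probability $1/k$, at cost $km^{o(1)}$. For $j\ge1$, the support of $b_j$ consists of ends of edges removed since level $j-1$ was last rebuilt. A removed edge is thus charged by $O(p_j/p_{j-1})=O(K)$ rebuilds of level $j$ in expectation. So the expected time is $m^{1+o(1)}$.

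When the process stops with $M=0$, we have $F\subseteq F^*$ and every component of $F$ has supply zero. Then $x^*$ vanishes outside $F$, and we read it off the forest $F$. We verify it by computing a complementary slack vector for the original costs. A run succeeds within a constant multiple of its expected time with constant probability, so $O(\log m)$ runs suffice.
\end{proof}

The algorithm of Section~3 uses planarity only through duality and through the emulators. Its two dominant terms are the $m^2/k$ of the staircase lemma and the $mk$ spent on the learner's mistakes. Whether planar minimum-cost flow has a strongly polynomial almost-linear algorithm remains open.

\end{document}
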